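# Hölder continuity of the density of states of the critical almost Mathieu operator: a sharp criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the integrated density of states of the critical almost Mathieu operator is Hölder continuous if and only if the partial quotients of the frequency have bounded averages. In that case, which includes the golden mean, transfer matrices grow at most polynomially on the spectrum, and the spectrum has positive Hausdorff dimension. For every other irrational frequency, hence for almost every frequency, the density of states measure has Hausdorff dimension zero.

## 1. Introduction

For irrational $\alpha\in(0,1)$ consider the critical almost Mathieu (Harper) operator
$$(H_\theta\psi)_n=\psi_{n+1}+\psi_{n-1}+2\cos 2\pi(\theta+n\alpha)\,\psi_n .$$
Let $\Sigma$ be its spectrum, $N$ its integrated density of states, $\nu=dN$, and $L$ its Lyapunov exponent. The transfer matrices $T_n(E,\theta)$ are the iterates, over the rotation by $\alpha$, of
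$$T(E,\theta)=\begin{pmatrix}E-2\cos2\pi\theta&-1\\1&0\end{pmatrix}.$$
Write $\alpha=[a_1,a_2,\dots]$, with convergents $p_k/q_k$, and put
$$S_k=a_1+\dots+a_k,\qquad \tau(\alpha)=\liminf_{k\to\infty}\frac{\log q_k}{S_k}.$$
Since $2^{(k-1)/2}\le q_k\le(1+S_k/k)^k$, we have $\tau(\alpha)>0$ if and only if $\sup_kS_k/k<\infty$.

### Previous results

The function $N$ is always log-Hölder continuous [CS]. At every non-critical coupling and Diophantine frequency it is $\frac12$-Hölder [AJ]; see also [GS]. Those proofs use positive Lyapunov exponents or almost reducibility, and both fail at critical coupling. There the following was known.

* For certain frequencies $N$ is not Hölder ([B, Ch. 8], [LS]). Avila, Last, Shamis and Zhou [ALSZ] proved that $\dim_H\Sigma=0$ when $\limsup q_k^{-1}\log q_{k+1}>0$. These frequencies form a null set.
* Always $\dim_H\Sigma\le\frac12$ [BJK].
* Helffer, Liu, Qu and Zhou [HLQZ] proved $\dim_H\Sigma>0$ for a dense null set of frequencies whose partial quotients are eventually large.
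* Qu and Wang [QW] recently proved $\dim_H\Sigma\ge d>0$ for almost every $\alpha$. Their proof needs a positive density of partial quotients $\ge2048$, so it excludes the golden mean. In the remark after their main theorem they state the expectation that $\dim_H\nu$ is a positive constant for almost every $\alpha$.

To my knowledge, neither Hölder continuity of $N$ nor positivity of $\dim_H\Sigma$ was known for the golden mean.

### New results

**Theorem A.** There is an absolute constant $C$ such that, for every irrational $\alpha$ and every $k\ge1$:

1. $\|T_n(E,\theta)\|\le e^{CS_k}$ for all $E\in\Sigma$, $\theta\in\mathbb R$ and $|n|\le q_k$;
2. $\nu(I)\le5/q_k$ for every interval $I$ of length at most $e^{-CS_k}$.

Let $\gamma(\alpha)$ be the supremum of the Hölder exponents of $N$, with $\gamma(\alpha)=0$ if there are none.

**Theorem B.** There are absolute constants $c,C>0$ such that, for every irrational $\alpha$,
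$$c\,\tau(\alpha)\le\gamma(\alpha)\le C\,\tau(\alpha).$$
Moreover:

1. If $\sup_k S_k/k<\infty$, then $N$ and $L$ are Hölder continuous on $\mathbb R$, and $\dim_H\Sigma\ge c\,\tau(\alpha)>0$. Also $\|T_n(E,\theta)\|\le C_\alpha(1+|n|)^{C/\tau(\alpha)}$ for all $n$, $\theta$ and $E\in\Sigma$.
2. If $\sup_kS_k/k=\infty$, then $\nu$ is carried by a set of Hausdorff dimension zero.

Case 1 contains the golden mean and all frequencies of bounded type. Case 2 contains almost every $\alpha$, because $a_1$ has infinite mean for the Gauss measure. So the expectation about $\dim_H\nu$ in [QW] is false. For $\alpha=[a,a,\dots]$, the optimal exponent is comparable to $\log(1+a)/a$.

### Method

Damanik and Gorodetski [DG] estimate the Hölder exponent for the Fibonacci Hamiltonian through an exact finite-dimensional renormalization, the trace map. The mass of a piece of spectrum is fixed by its renormalization depth, and its length is controlled by the cost of each step. We carry this idea over to Harper's operator.

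The trace map is replaced by the monodromization of Buslaev and Fedotov [BF]; see also [F]. They showed that minimal entire solutions have monodromy matrices that are trigonometric polynomials of degree one. The coefficients of those matrices are only meromorphic in the energy. The main new point here is an a priori bound: the renormalization can always be performed, it stays in a fixed compact set, and a step with partial quotient $a$ costs at most $e^{Ca}$ (Sections 2–4). Section 5 proves a matching lower bound.

We use the fact that $L=0$ on $\Sigma$ [BJ], and standard facts on the Thouless formula, Weyl solutions and rotation numbers [DF, H].

**Notation.** Put $e(x)=e^{2\pi ix}$. Let $R(\phi)$ be the rotation by $\phi$, let $\sigma=\operatorname{diag}(1,-1)$, and let $\|x\|_{\mathbb T}=\operatorname{dist}(x,\mathbb Z)$. Write $f^*(x)=\overline{f(\bar x)}$, and call $f$ *real* if $f=f^*$. Constants $c,C$ are absolute unless a dependence is indicated.

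The iterates of a cocycle $(\alpha,A)$ are $A_n(x)=A(x+(n-1)\alpha)\cdots A(x)$ and $A_{-n}(x)=A_n(x-n\alpha)^{-1}$. The cocycle is *expanding* if $\inf_{x\in\mathbb R}\|A_n(x)\|$ grows exponentially.

## 2. A compact family of cocycles

Let $\mathcal H$ be the set of matrix functions
$$A(x)=Z+Qe(-x)+\bar Qe(x),\qquad Z\text{ real},\quad\det A\equiv1,\quad|\operatorname{tr}Q|=1 .$$
Let $\mathcal K=\{A\in\mathcal H:\sup_{\mathbb R}\|A\|\le30\}$. This set is compact. For $E\in\Sigma$, the matrix $T(E,\cdot)$ lies in $\mathcal K$, and its cocycle is not expanding since $L(E)=0$.

**Lemma 1.** There is an absolute $Y\ge1$ with the following property. For $A\in\mathcal K$ and $\alpha\in\mathbb R$ there are holomorphic 1-periodic functions $U$ and $h$ on $\{\operatorname{Im}x>Y-1\}$, with $\det U=1$, $\|U\|\le C$ and $|h(x)|\le C|e(x)|$, such that
$$A(x)U(x)=U(x+\alpha)\operatorname{diag}(\lambda(x),\lambda(x)^{-1}),\qquad \lambda(x)=(\operatorname{tr}Q)\,e(-x)\,e^{h(x)} .$$

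*Proof.* Since $\det Q=0$, the matrix $Q/\operatorname{tr}Q$ is a rank one idempotent of bounded norm. Put $z=e(x)$ and $q=e(\alpha)$. After a bounded constant conjugation,
$$\frac{zA}{\operatorname{tr}Q}=\begin{pmatrix}a&b\\c&d\end{pmatrix}=\operatorname{diag}(1,0)+O(z).$$
For a small absolute $r$, the equations
$$u(qz)=\frac{c+d\,u(z)}{a+b\,u(z)},\qquad s(z)=\frac{d\,s(qz)-b}{a-c\,s(qz)}$$
are fixed point equations for contractions of the unit ball of $H^\infty(|z|<r)$. Their solutions are $O(z)$. Take $U$ with columns $(1,u)^t$ and $(s,1)^t/(1-us)$, and take $h=\log(a+bu)$. ∎

A *real periodic line field* is a family of lines $\mathbb Cv(x)$, where $v:\mathbb C\to\mathbb C^2\setminus\{0\}$ is entire and real, and $v(x+1)\parallel v(x)$.

We may always normalize $v$ so that $v(x+1)=\pm v(x)$. Indeed, $v(x+1)=\pm e^{g(x)}v(x)$ with $g$ real and entire. By Guichard's classical theorem, $g(x)=\phi(x+1)-\phi(x)$ for some entire $\phi$. Replace $v$ by $e^{-(\phi+\phi^*)/2}v$.

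**Lemma 2.** For $A\in\mathcal K$ and $\alpha\in\mathbb R$, no real periodic line field satisfies $A(x)v(x)\parallel v(x+\alpha)$.

*Proof.* Otherwise, with $v$ normalized, $A(x)v(x)=m(x)v(x+\alpha)$, where $m$ is real, entire, periodic and zero-free. Then $m=\pm e^g$ with $g$ real, hence periodic. So $\int_0^1\log|m(t+iy)|\,dt$ does not depend on $y$.

Some component $c$ of $U^{-1}v$ is not identically zero. It satisfies $\lambda(x)^{\pm1}c(x)=m(x)c(x+\alpha)$, and $|c|$ is periodic. Integrating logarithms shows that the integral above equals $\pm2\pi y$ for $y>Y$, a contradiction. ∎

**Lemma 3.** Let $M\in\mathcal H$ and $\alpha\in\mathbb R$, and suppose $(\alpha,M)$ is not expanding. There is a real entire $B:\mathbb C\to SL_2(\mathbb C)$, with $B(x+1)=\pm B(x)$ and $\|B(x)\|=O_M(e^{\pi|\operatorname{Im}x|})$, such that $B(x+\alpha)^{-1}M(x)B(x)\in\mathcal K$.

*Proof.* The set $\mathcal K$ is invariant under real translations of $x$ and under conjugation by $\sigma$. So we may freely translate $x$ and conjugate by constants in $GL_2(\mathbb R)$. After a translation,
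$$M=M_0+M_1\cos2\pi x+M_2\sin2\pi x,\qquad \operatorname{tr}M_1=2,\quad\operatorname{tr}M_2=0 .$$
The quadratic form $\det$ has signature $(2,2)$ on real matrices and $(1,2)$ on traceless ones. The identity $\det M\equiv1$ says that the $M_i$ are mutually orthogonal for this form, and that
$$\det M_1=\det M_2=:d,\qquad\det M_0=1-d.$$
The matrix $X=M_1-I$ is traceless and orthogonal to $M_2$, and $\det X=d-1$.

Suppose $d>0$. By the signatures, $X$ and $M_0$ each lie in a negative definite subspace. Hence $d=1$ and $X=M_0=0$. Then $M$ is conjugate to $R(2\pi x)\in\mathcal K$.

Suppose $d\le0$. Put $\eta=\sqrt{-d}$, $\xi=\sqrt{1-d}$ and $r=\sqrt{(\xi-1)/(\xi+1)}$. Conjugate so that $X=\xi\sigma$. Then $M_2$ is off-diagonal, with product of entries $\eta^2$, and $(M_0)_{22}=r^2(M_0)_{11}$.

If $\eta>0$, a diagonal conjugation makes both entries of $M_2$ equal to $\eta$. If $\eta=0$, a diagonal conjugation makes the off-diagonal entries of $M_0$ equal to $-1$ and $1$, and orthogonality forces $M_2=0$. In both cases
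$$M=\begin{pmatrix}w+(1+\xi)\cos2\pi x&-b+\eta\sin2\pi x\\ b+\eta\sin2\pi x&r^2w+(1-\xi)\cos2\pi x\end{pmatrix},\qquad r^2w^2+b^2=\xi^2 .$$

*Case $\eta\le1$.* All entries except the first are at most $3$ in modulus. If $|w|\ge20$, the cone $|v_2|\le|v_1|$ is invariant and uniformly expanded, which is excluded. So $|w|<20$ and $M\in\mathcal K$.

*Case $\eta>1$.* Write $rw=\xi\cos2\phi$ and $b=\xi\sin2\phi$. Put $D=\operatorname{diag}(r^{-1/2},r^{1/2})$ and $D'=\xi I+\eta\sigma$. Multiplying out gives
$$M=D\,R(\phi+\pi x)\,D'\,R(\phi-\pi x)\,D .$$
Conjugating the cocycle by $D^{-1}R(\pi x)$ gives
$$\tilde M=R(-\pi x-\pi\alpha)\,D^2\,R(\phi+\pi x)\,D'R(\phi).$$
Since $D^2=\eta^{-1}(\xi I+\sigma)$, the nonconstant part of $\tilde M$ is
$$\eta^{-1}R(-2\pi x-\pi\alpha-\phi)\,\sigma D'R(\phi).$$
It has trace $2\cos(2\pi x+\pi\alpha)$ and determinant $-\eta^{-2}$. Thus $\tilde M\in\mathcal H$, with $\eta$ replaced by $1/\eta$. It is not expanding, so the previous case applies. ∎

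## 3. Renormalization with a priori bounds

**Theorem 4.** Let $\alpha\in(0,1)$ be irrational and $A\in\mathcal K$, with $(\alpha,A)$ not expanding. There are $A'\in\mathcal K$, with $(1/\alpha,A')$ not expanding, and a real entire $\Psi:\mathbb C\to SL_2(\mathbb C)$ such that
$$\Psi(x+\alpha)=\pm A(x)\Psi(x),\qquad\Psi(x+1)=\Psi(x)A'(x/\alpha)^{-1},\tag{1}$$
$$\log\|\Psi(t+iy)\|\le C(1+|t|)/\alpha\qquad(t\in\mathbb R,\ |y|\le4).\tag{2}$$

Iterating (1) gives the following formula, as in [FS]. If $x+n\alpha=x'+m$ with $m\in\mathbb Z$, then
$$A_n(x)=\pm\Psi(x')\,A'_m(x'/\alpha)^{-1}\,\Psi(x)^{-1}.\tag{3}$$
Here $A'$ is iterated with frequency $1/\alpha$, or equivalently $\{1/\alpha\}$.

Throughout the proof put $\zeta=e(x/\alpha)$. We regard $\alpha$-periodic functions of $x$ as functions of $\zeta$. The shift $x\mapsto x+1$ rotates $\zeta$.

### Step 1. A solution near $+i\infty$

Take $U,h,\lambda$ from Lemma 1. Write $\operatorname{tr}Q=e(\vartheta)$ with $0\le\vartheta<1$, and put $w=x-iY$. Then $h=\sum_{n\ge1}h_ne(nw)$ with $\sum|h_n|\le C$. Let $m_n\ge0$ be the integer nearest to $n\alpha$, and let $\delta_n=n\alpha-m_n$. For $\operatorname{Im}w>0$ define
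$$\phi(x)=\sum_{n\ge1}h_n\,\frac{e(nw)-e(m_nw/\alpha)}{e(n\alpha)-1}.$$
The numerator is at most $2\pi|w||\delta_n|/\alpha$ in modulus, and the denominator is at least $4|\delta_n|$. So the series converges, $|\phi|\le C|w|/\alpha$, and $\phi(x+\alpha)-\phi(x)=h(x)$. Also
$$\phi(x+1)-\phi(x)=\sum_nh_n\,e(m_nw/\alpha)\,\frac{1-e(m_n/\alpha)}{e(n\alpha)-1}.$$
These fractions are $O(1/\alpha)$ and vanish when $m_n=0$. Hence the sum tends to $0$ as $\operatorname{Im}x\to\infty$.

On $\operatorname{Im}x>Y$ set
$$f(x)=\exp\Big(-\frac{\pi i\,x(x-\alpha)}{\alpha}+\frac{2\pi i\vartheta x}{\alpha}+\phi(x)\Big),\qquad F=U\operatorname{diag}(f,1/f).$$
Then $f(x+\alpha)=\lambda(x)f(x)$, and therefore
$$F(x+\alpha)=A(x)F(x),\qquad F(x+1)=F(x)\operatorname{diag}(\mu,1/\mu).\tag{4}$$
Here $\mu=f(x+1)/f(x)$ is $\alpha$-periodic, and $\zeta\mu\to\mu_0$ as $\zeta\to0$, with $|\mu_0|=1$. Finally,
$$\log|f(t+iy)|=2\pi ty/\alpha+O\big((|t|+y)/\alpha\big).\tag{5}$$

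### Step 2. An entire solution

The quotient of $\mathbb C\times\mathbb C^2$ by $(x,v)\mapsto(x+\alpha,A(x)v)$ is a holomorphic vector bundle over $\{\zeta\in\mathbb C^*\}$. Its sections are the solutions of $\psi(x+\alpha)=A(x)\psi(x)$.

Extend it to the Riemann sphere by declaring the columns of $F$ and of $F^*$ to be frames at $0$ and at $\infty$. We call $F^{-1}\psi$ and $(F^*)^{-1}\psi$ the *coordinates* of $\psi$ at the two ends. The determinant bundle is trivial, and $\psi\mapsto\psi^*$ preserves global sections. By the Birkhoff–Grothendieck theorem the bundle is $\mathcal O(n)\oplus\mathcal O(-n)$ for some $n\ge0$.

*Case $n=0$.* Choose a real basis of global sections as the columns of $\Psi$. The determinant is a nonzero real constant, which we normalize to $1$. The matrix $G=F^{-1}\Psi$ is holomorphic and invertible at $\zeta=0$. By (4),
$$\Psi(x+1)^{-1}\Psi(x)=G(x+1)^{-1}\operatorname{diag}(1/\mu,\mu)\,G(x).$$
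The left side is real, entire and $\alpha$-periodic. The right side has a simple pole at $\zeta=0$, whose residue has trace $\mu_0$. So this matrix equals $M(x/\alpha)$ with $M\in\mathcal H$.

*Case $n\ge1$.* All global sections lie in $\mathcal O(n)$. Let $\psi$ be one with an $n$-fold zero at $\zeta=0$, and hence no other zero. Then $\psi^*$ is a constant multiple of $\zeta^{-n}\psi$. After rescaling $\psi$, the function $\chi=e^{-\pi inx/\alpha}\psi$ is real. It has no zeros, and $\chi(x+\alpha)=(-1)^nA(x)\chi(x)$.

Put $\varepsilon=e^{-\pi|\operatorname{Im}x|/\alpha}$ and $\chi_j(x)=\chi(x+j)$. By (4), the coordinates of $\chi_j$ are $O(\varepsilon^{n-2j})$ at both ends for $j=0,1,2$. (In this step implied constants may depend on $A$ and $\alpha$.)

The function $W=\det(\chi_1,\chi_0)$ is entire, $\alpha$-periodic and $O(\varepsilon^{2n-2})$. So it is constant. It is nonzero by Lemma 2, and hence $n=1$. It follows that $\chi_2=v\chi_1-\chi_0$, where $v=\det(\chi_2,\chi_0)/W$ is real, entire and $\alpha$-periodic.

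At the upper end the coordinates of $\chi$ are $e^{\pi ix/\alpha}\big((c_1,c_2)+o(1)\big)$. By (4), $|W|=|c_1c_2|$, so $c_1\ne0$. The first coordinate of $\chi_j$ therefore has modulus asymptotic to $|c_1|\varepsilon^{1-2j}$. This gives $|\zeta v|\to1$. Thus $v$ is a trigonometric polynomial of degree one in $x/\alpha$ with unimodular leading coefficient.

Take $\Psi=(\chi_1,\chi_0/W)$. Then $\Psi(x+1)^{-1}\Psi(x)$ is a constant real conjugate of $\begin{pmatrix}0&-1\\1&v\end{pmatrix}$. Again it equals $M(x/\alpha)$ with $M\in\mathcal H$.

In both cases, (3) with $M$ in place of $A'$ and $x,x'\in[0,1)$ shows that $(1/\alpha,M)$ is not expanding. Apply Lemma 3 to $(1/\alpha,M)$, call the resulting matrix $A'$, and replace $\Psi(x)$ by $\Psi(x)B(x/\alpha)$. This gives (1), together with
$$F^{-1}\Psi=O_{A,\alpha}(|\zeta|^{-1})\qquad(\zeta\to0).\tag{6}$$

### Step 3. The size of $\Psi$ far from the real axis

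Let $U',\lambda'$ be given by Lemma 1 for $(1/\alpha,A')$. For $\operatorname{Im}x>Y$ put $\Gamma(x)=F(x)^{-1}\Psi(x)U'(x/\alpha)$. Then $\Gamma(x+\alpha)=\pm\Gamma(x)$ and
$$\Gamma(x+1)=\operatorname{diag}(1/\mu,\mu)\,\Gamma(x)\operatorname{diag}(1/\lambda',\lambda'),\qquad\lambda'=\lambda'(x/\alpha).$$
By (6), the squares of the entries of $\Gamma$ are meromorphic at $\zeta=0$, with poles of order at most $2$. The product $\mu\lambda'$ has a pole there, while rotation preserves orders. So $\Gamma_{11}=\Gamma_{22}=0$, and $\Gamma_{21}=-1/\Gamma_{12}$.

It follows that $\log|\Gamma_{12}(t+iy)|=j\pi y/\alpha+P$, where $|j|\le2$ and $P$ is harmonic in the whole disc $|\zeta|<e^{-2\pi Y/\alpha}$. Put $\ell=\log\|\Psi\|$. Since $U$ and $U'$ are bounded, $\ell=\big|\log|f\Gamma_{12}|\big|+O(1)$. By (5),
$$\ell(t+iy)=\big|2\pi ty/\alpha+P(t+iy)\big|+O\big((|t|+y)/\alpha\big),\qquad y>Y,\tag{7}$$
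with an absolute implied constant. It remains to bound $P$.

### Step 4. Proof of (2)

The function $\ell$ is subharmonic and even in $y$. By (1),
$$|\ell(x+\alpha)-\ell(x)|\le C(1+|\operatorname{Im}x|).\tag{8}$$
So $\ell$ grows at most linearly in each horizontal strip, and is bounded there by its Poisson integral.

Put $\Lambda(y)=\max_{0\le t\le\alpha}\ell(t+iy)$. In a strip of width $d$, the mean horizontal displacement under harmonic measure is at most $Cd$. With (8), this gives approximate convexity:
$$\Lambda(sy_1+(1-s)y_2)\le s\Lambda(y_1)+(1-s)\Lambda(y_2)+CR^2/\alpha\tag{9}$$
whenever $0\le s\le1$, $|y_1|,|y_2|\le R$ and $R\ge1$.

*The oscillation of $P$.* Let $p$ be the value of $P$ at $\zeta=0$. For $i=1,2$ let $P_i$ be the maximum of $|P|$ on the line $\operatorname{Im}x=Y+i$. By (9) and evenness, $\Lambda(Y+1)\le\Lambda(Y+2)+C/\alpha$. Hence (7) gives $P_1\le P_2+C/\alpha$.

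Apply Harnack's inequality to $P_1-P$ if $p\ge0$, and to $P_1+P$ otherwise. The two circles have ratio of radii $e^{-2\pi/\alpha}<1/5$, so
$$|P-p|\le\tfrac12(P_1-|p|)\qquad\text{for }y\ge Y+2 .$$
In particular $P_2-|p|\le\frac12(P_1-|p|)$. Together with $P_1\le P_2+C/\alpha$, this yields $P_1-|p|\le C/\alpha$. Thus (7) holds for $y\ge Y+2$ with $P$ replaced by the constant $p$.

*The size of $p$.* Let $R\ge Y+4$ and $t_0=-p\alpha/(2\pi R)$. Then
$$\ell(s\pm iR)\le2\pi R|s-t_0|/\alpha+C(|s|+R)/\alpha .$$
The Poisson bound gives $\ell(t)\le C(R^2+|t_0|)/\alpha$ for real $t$ with $|t-t_0|\le1$. Moving along the real axis by (8), we get
$$\Lambda(0)\le C_1R^2/\alpha+C_1|p|/R,$$
with $C_1$ independent of $R$.

On the other hand, $\Lambda(R)$ and $\Lambda(2R)$ both equal $|p|+O(R/\alpha)$. So (9) at heights $0,R,2R$ gives $\Lambda(0)\ge|p|-CR^2/\alpha$.

Fix an absolute $R\ge\max(2C_1,Y+4)$. Then $|p|\le C/\alpha$, and hence $\Lambda(\pm R)\le C/\alpha$. Now (9) and (8) give (2). This proves Theorem 4. ∎

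## 4. Proof of Theorem A and of Theorem B(1)

Let $\alpha_0=\alpha$ and $\alpha_{j+1}=\{1/\alpha_j\}$, so that $a_{j+1}\le1/\alpha_j\le2a_{j+1}$. Put $\beta_j=\alpha_0\cdots\alpha_{j-1}$. We use the standard relations
$$q_j\alpha-p_j=(-1)^j\beta_{j+1},\qquad q_j\beta_j+q_{j-1}\beta_{j+1}=1,\qquad\alpha_j\alpha_{j+1}<\tfrac12 .$$
Fix $E\in\Sigma$ and set $A^{(0)}=T(E,\cdot)$. Applying Theorem 4 repeatedly to $(\alpha_j,A^{(j)})$ produces $\Psi_j$ and $A^{(j+1)}\in\mathcal K$ for all $j\ge0$.

**Theorem A(1).** It suffices to treat $0\le n_0\le q_k$. Apply (3) $k$ times, always with $x,x'\in[0,1)$. The successive numbers of iterates satisfy $0\le n_{j+1}\le n_j\alpha_j+1$. Hence $n_k\le n_0\beta_k+4\le5$. By (2),
$$\|T_{n_0}(E,\theta)\|\le30^5\prod_{j<k}e^{C/\alpha_j}\le e^{C'S_k}.$$

**Theorem A(2).** Let $n=q_k$, let $B$ be the bound just obtained, and put $\varepsilon=1/(2nB)$. We claim that every Dirichlet restriction $H_{[1,n]}$ has at most one eigenvalue in $[E-\varepsilon,E+\varepsilon]$.

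Otherwise there is a unit vector $\psi$ with $\psi_1=0$ such that $g=(H_{[1,n]}-E)\psi$ has norm at most $\varepsilon$. Variation of constants gives $|\psi_m|\le B\sum_j|g_j|\le B\sqrt n\,\varepsilon$. Then $\|\psi\|\le\frac12$, a contradiction.

Cutting a box of length $Jn$ into $J$ boxes of length $n$ is a perturbation of rank at most $2J$. So the long box has at most $5J$ eigenvalues in this window. Letting $J\to\infty$ gives $\nu([E-\varepsilon,E+\varepsilon])\le5/n$. Since $q_k\le2^{S_k}$, and intervals missing $\Sigma$ have no mass, (2) follows. ∎

**Theorem B(1) and the bound $\gamma\ge c\tau$.** Suppose $\tau(\alpha)>0$. Then $a_k=O(k)$, so $\log q_{k+1}/\log q_k\to1$. If $e^{-CS_{k+1}}<|I|\le e^{-CS_k}$, Theorem A gives
$$\nu(I)\le5/q_k\le5\,|I|^{\log q_k/(CS_{k+1})}.$$
Thus $\gamma(\alpha)\ge\tau(\alpha)/C$. The mass distribution principle gives $\dim_H\Sigma\ge\gamma(\alpha)$. The polynomial bound follows from Theorem A(1) by choosing $k$ with $q_{k-1}<|n|\le q_k$. Finally, Hölder continuity passes from $N$ to $L$ through the Thouless formula; see [GS, Lemma 10.3] or [ALSZ, §2]. ∎

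## 5. Lower bounds for transfer matrices

We show that a large partial quotient $a_{j+1}$ produces growth $e^{ca_{j+1}}$ unless $q_jN(E)$ is close to $\frac12$ modulo $1$. We then show that these factors multiply.

### 5.1. Rotation numbers

Let $\operatorname{rot}$ be the translation number on the universal cover of $SL_2(\mathbb R)$, normalized so that a half-turn counts as $1$. It has the following standard properties.

* It is continuous, $\operatorname{rot}(g^n)=n\operatorname{rot}g$, and $|\operatorname{rot}(gh)-\operatorname{rot}g-\operatorname{rot}h|\le2$.
* It differs by at most $1$ from the angular displacement of any direction.
* Lifts of $\pm I$ are central and change it by integers.
* If $|\operatorname{tr}g|\le2$, then $\operatorname{tr}g=2\cos(\pi\operatorname{rot}g)$.

Let $\alpha$ be irrational and let $A$ be null-homotopic on $\mathbb R/\mathbb Z$, with periodic lift $\tilde A$. Then $n^{-1}\operatorname{rot}\tilde A_n(t)$ converges uniformly to a constant [H]. Its class modulo $1$ is denoted $\rho(\alpha,A)$. For the Schrödinger cocycle, $\rho\equiv-N(E)$.

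**Lemma 5.** Every $A^{(j)}$ is null-homotopic, and
$$\rho(\alpha_j,A^{(j)})\equiv\pm q_jN(E)+O(\alpha_j)\pmod 1 .$$

*Proof.* Consider one step of Theorem 4 with $A$ null-homotopic. Lift $\Psi|_{\mathbb R}$ to $\tilde\Psi$. Then $\tilde\Psi(t+\alpha)\tilde\Psi(t)^{-1}$ is a periodic lift of $\pm A$. Hence
$$\operatorname{rot}\tilde\Psi(t)=rt/\alpha+o(t)\qquad(t\to+\infty)$$
for a real number $r\equiv\rho(\alpha,A)$.

The lift $\tilde A'(t/\alpha)=\tilde\Psi(t+1)^{-1}\tilde\Psi(t)$ has translation number $o(t)$. So $A'$ has degree zero and this lift is periodic. Its iterates telescope, so its rotation number is $-r/\alpha$.

Some entry of $\Psi(0)$ has modulus at least $\frac12$. By (2) and Jensen's formula, that entry has at most $C/\alpha$ zeros in $[0,2]$. Its column therefore makes at most $C/\alpha$ half-turns on $[0,2]$. This gives $|\operatorname{rot}\tilde A'|\le C/\alpha$, and hence $|r|\le C$.

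We obtain real numbers $r_j\equiv\rho(\alpha_j,A^{(j)})$ with $|r_j|\le C$, such that $n_j=r_j/\alpha_j+r_{j+1}$ is an integer. Note that $|n_j|\le Ca_{j+1}$. Iterating $r_j=\alpha_j(n_j-r_{j+1})$ gives
$$r_0=\sum_{i<j}n_i(q_i\alpha-p_i)+(-1)^j\beta_jr_j .$$
The integer $l=\sum_{i<j}n_iq_i$ is $O(q_j)$. So $\|q_jl\alpha\|_{\mathbb T}\le Cq_j\beta_{j+1}\le C\alpha_j$. Also $q_j\beta_j=1+O(\alpha_j)$. Multiplying the displayed identity by $q_j$ proves the lemma. ∎

In the next two lemmas, $\alpha,A,A',\Psi$ are as in Theorem 4, and
$$K=\max_{0\le t\le1}\|\Psi(t)\|.$$
By (1), $\|\Psi(t)\|\le30^{1+|t|}K$ on $\mathbb R$. Consequently
$$\|A_n(t)\|\le CK^2\qquad(t\in\mathbb R,\ 0\le n\le1/\alpha).\tag{10}$$

**Lemma 6.** For each $\delta>0$ there is $c_\delta>0$ with the following property. If $A$ is null-homotopic, $\|\rho(\alpha,A)-\frac12\|_{\mathbb T}\ge\delta$ and $\alpha<c_\delta$, then $K\ge e^{c_\delta/\alpha}$.

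*Proof.* Otherwise there is a sequence with $\alpha\to0$, $\alpha\log K\to0$, $A\to A_\infty\in\mathcal K$, and $\|\rho-\frac12\|_{\mathbb T}\ge\delta$.

Suppose some $A_\infty(t)$ is hyperbolic. All nearby matrices preserve and expand a common cone, and an orbit spends a time of order $1/\alpha$ near $t$. This contradicts (10). Hence $|\operatorname{tr}A_\infty|\le2$ everywhere. After a translation, this forces $\operatorname{tr}A_\infty(t)=2\cos2\pi t$.

The function $\varrho(t)=\operatorname{rot}\tilde A_\infty(t)$ is continuous and periodic, with $\cos\pi\varrho(t)=\cos2\pi t$. So it moves linearly from an even integer to an adjacent integer on $[0,\frac12]$, and returns linearly on $[\frac12,1]$. Its mean is $\frac12$ modulo $1$.

For every $n$, the lifted rotation number differs from $n^{-1}\int_0^1\operatorname{rot}\tilde A_n$ by at most $2/n$. For fixed $n$, the latter quantity tends to $\int_0^1\varrho$ along the sequence. So $\rho(\alpha,A)\to\frac12$, a contradiction. ∎

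### 5.2. No cancellation

**Lemma 7.** For each $\eta>0$ there is $c_\eta>0$ with the following property. If $\alpha<c_\eta$ and $K\ge e^{\eta/\alpha}$, then for all $y\in\mathbb R$ and $u\in\mathbb R^2$ there is $x\in\alpha(y+\mathbb Z)$ with $|x|\le3$ and
$$\|\Psi(x)u\|\ge c_\eta K\|u\| .$$

*Proof.* We may assume $\eta\le1$. If the lemma fails, there is a sequence with $\alpha\to0$, $K\ge e^{\eta/\alpha}$, $y\in[0,1]$ and $\|u\|=1$, along which $\|\Psi(x)u\|=o(K)$ uniformly over the admissible $x$. In this proof constants may depend on the sequence.

Put $m=\lfloor1/\alpha\rfloor$. Choose $x_0\in\alpha\mathbb Z\cap[0,1]$ such that $\|\Psi\|$ takes the value $K$ in $[x_0,x_0+\alpha]$. The Poisson bound in the strip $0\le\operatorname{Im}x\le1$, with (2) on its upper edge, gives
$$\log\|\Psi(t+is)\|\le\log K+C+C|s|/\alpha\qquad(|t|\le3,\ |s|\le1).$$
So, along a subsequence, $K^{-1}\Psi(x_0+\alpha z)$ converges locally uniformly to a real entire function $\Phi(z)$, with $\Phi\not\equiv0$ and $\det\Phi\equiv0$. We may also assume that
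$$A'\to A'_\infty,\qquad\{1/\alpha\}\to a,\qquad y\to y_\infty,\qquad u\to u_\infty,$$
and that $\Phi(z+1)=J\Phi(z)$ for a constant $J\in SL_2(\mathbb R)$.

By (1),
$$K^{-1}\Psi(x_0+\alpha(z+m))\to\Phi^+(z):=\Phi(z-a)A'_\infty(z-a)^{-1}.$$
Therefore, with suitable signs,
$$\pm K^{-2}A_m(x_0+\alpha z)\to X(z):=\Phi^+(z)\operatorname{adj}\Phi(z).$$
Both $\Phi(y_\infty)$ and $\Phi^+(y_\infty)$ annihilate $u_\infty$. Hence $X(y_\infty)=0$. We show that this is impossible.

*The zeros of $X$.* Take a column of $\operatorname{adj}\Phi$ that is not identically zero, and divide it by a real entire function having exactly its zeros. This gives a real, entire, zero-free $v$ with $\Phi v=0$. Since $\Phi(z+1)=J\Phi(z)$, it spans a real periodic line field. Normalize it so that $v(z+1)=\pm v(z)$.

Then $\Phi(z)=w(z)\det(v(z),\cdot)$ for an entire vector function $w\not\equiv0$ with $w(z+1)=\pm Jw(z)$. It follows that
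$$X(z)=\pm g(z)\,w(z-a)\det(w(z),\cdot),\qquad g(z)=\det\big(v(z-a),\,A'_\infty(z-a)^{-1}v(z)\big).$$
The function $g$ is real and 1-periodic. By Lemma 2 applied to $(a,A'_\infty)$, it is not identically zero. So $X\not\equiv0$.

Since $X$ has a real zero, so does $g$ or $w$. If $g$ does, then it has at least two real zeros per period, counted with multiplicity, because it is real and periodic. If $w$ does, then each of $w(z)$ and $w(z-a)$ has a real zero in every period. Either way, a nonzero entry of $X$ has at least $4R-O(1)$ zeros in $[-R,R]$.

*The growth of $X$.* Put $\Theta(s)=\log\sup_t\|A_m(t+is)\|$. This function is even and convex. By (10) and $X\not\equiv0$,
$$\Theta(0)=2\log K+O(1)\ge\eta m$$
far enough along the sequence. By Lemma 1, for large $s$,
$$\Theta(s)\le m(2\pi s+Ce^{-2\pi s})+C .$$
Fix a large $s_1\ge1$ with $Ce^{-2\pi s_1}<\eta/4$. Eventually $\Theta(s_1)-\Theta(0)\le m(2\pi s_1-\eta/2)$. Convexity then gives
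$$\Theta(s)\le\Theta(0)+\kappa m|s|\quad(|s|\le s_1),\qquad\kappa=2\pi-\frac{\eta}{2s_1}<2\pi .$$
In the limit, $\|X(z)\|\le Ce^{\kappa|\operatorname{Im}z|}$.

Jensen's formula on $|z|=R$ now yields $4R-O(\log R)\le2\kappa R/\pi$. This is false for large $R$. ∎

### 5.3. Multiplying the levels

For $\delta>0$ and $t\in[0,1]$ put
$$S_k^\delta(t)=\sum\big\{a_{j+1}:\ 0\le j<k,\ \|q_jt-\tfrac12\|_{\mathbb T}\ge\delta\big\}.$$

**Proposition 8.** If $E\in\Sigma$ and $S_k^\delta(N(E))\ge S_k/2$, then
$$\max_{0\le n\le Cq_k}\ \sup_\theta\|T_n(E,\theta)\|\ge\exp(c_\delta S_k-C_\delta k).$$

*Proof.* A *chain* is a sequence $x_0,\dots,x_k$ with $x_k=0$, $|x_j|\le3$ and $x_j\in\alpha_j(x_{j+1}+\mathbb Z)$ for $j<k$. Put $\Pi_j=\Psi_j(x_j)\cdots\Psi_{k-1}(x_{k-1})$, and $\Pi_k=I$.

*Any two chains differ by a transfer matrix.* Given chains $(x_j)$ and $(x_j')$, we claim that there are integers $n_j$ with
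$$x_j'\equiv x_j+n_j\alpha_j\pmod1,\qquad\Pi_j'\Pi_j^{-1}=\pm A^{(j)}_{n_j}(x_j).$$
This holds for $j=k$ with $n_k=0$. Suppose it holds for $j+1$. Then $n_j=(x_j'-x_j-n_{j+1})/\alpha_j$ is an integer, and (1) gives
$$\Pi_j'\Pi_j^{-1}=\pm\Psi_j(x_j')\,\Psi_j(x_j+n_{j+1})^{-1}=\pm A^{(j)}_{n_j}(x_j).$$
This proves the claim. It also gives $|n_0|\le6\sum_{j=1}^k\beta_j^{-1}\le Cq_k$.

*Every vector is stretched by some chain.* Let $K_j=\max_{[0,1]}\|\Psi_j\|$. By Lemmas 5 and 6 there is $b=b(\delta)>0$ such that $K_j\ge e^{b/\alpha_j}$ whenever $j$ is counted in $S_k^\delta(N(E))$ and $\alpha_j$ is small in terms of $\delta$. Put $\eta=b/8$.

Given a unit vector $u$, choose $x_{k-1},\dots,x_0$ successively, as follows.

* If the hypotheses of Lemma 7 hold at level $j$, use it to multiply the norm of the current vector by at least $c_\eta K_j$.
* Otherwise take $x_j\in[0,\alpha_j)$. The norm is then multiplied by at least $1/K_j\ge e^{-\eta/\alpha_j-C_\delta}$. Here (2) covers the case where $\alpha_j$ is not small.

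Altogether,
$$\log\|\Pi_0u\|\ge bS_k^\delta(N(E))-2\eta S_k-C_\delta k\ge bS_k/4-C_\delta k .$$

Now take any chain and a unit vector $u$ with $\|\Pi_0u\|\le1$. Take a second chain that stretches this $u$ as above. Then $\|\Pi_0'\Pi_0^{-1}\|\ge\exp(bS_k/4-C_\delta k)$. Since $\sup_\theta\|T_{-n}\|=\sup_\theta\|T_n\|$, the proposition follows. ∎

## 6. End of the proof of Theorem B

**Lemma 9.** Let $E\in\Sigma$ and $0<\gamma\le1$. If $\nu([E-r,E+r])=O(r^\gamma)$, then $\sup_\theta\|T_n(E,\theta)\|=O(n^{2/\gamma})$.

*Proof.* Let $0<\varepsilon\le1$. The Thouless formula and $L(E)=0$ give
$$L(E+i\varepsilon)=\int_0^\infty\nu([E-r,E+r])\,\frac{\varepsilon^2\,dr}{r(r^2+\varepsilon^2)}=O(\varepsilon^\gamma).\tag{11}$$

Let $\psi$ be the solution at energy $E+i\varepsilon$ that is square summable at $+\infty$. Put
$$W_j=\operatorname{Im}(\psi_{j-1}\bar\psi_j)=\varepsilon\sum_{l\ge j}|\psi_l|^2,$$
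and normalize $W_0=1$. The standard formula $L(E+i\varepsilon)=-\int\log|\psi_0/\psi_{-1}|\,d\theta$ implies
$$\int_0^1\log(W_0/W_n)\,d\theta=2nL(E+i\varepsilon).\tag{12}$$
The integrand is nonnegative.

Suppose $W_n\ge\frac12$ at some phase $\theta$. Let $u$ be a real solution at energy $E$ with $u_0^2+u_{-1}^2=1$, and put $D_j=u_j\psi_{j-1}-u_{j-1}\psi_j$. Then
$$D_{j+1}-D_j=-i\varepsilon u_j\psi_j,\qquad u_jW_j=\operatorname{Im}(D_j\bar\psi_j).$$
For $0\le j\le n$ this gives $|u_j|\le2|D_j||\psi_j|$ and $|D_{j+1}|\le(1+2\varepsilon|\psi_j|^2)|D_j|$. Hence $|D_j|\le e^2|D_0|$.

We have $|\psi_j|\le C\varepsilon^{-1/2}$ for $j\ge-1$, using the equation for $j=-1$. It follows that $\|T_n(E,\theta)\|\le C_2/\varepsilon$, with $C_2$ absolute.

Let $B=\sup_\theta\|T_n(E,\theta)\|$. We may assume $B\ge4C_2$, and we take $\varepsilon=4C_2/B$. The matrix $T_n$ is a trigonometric polynomial of degree $n$ in $\theta$. By Bernstein's inequality, $\|T_n\|\ge B/2$ on an interval of length $c/n$. On that interval we must have $W_n<\frac12$.

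So (12) gives $L(E+i\varepsilon)\ge c/n^2$. Comparing with (11) yields $B^\gamma=O(n^2)$. ∎

Fix a sequence $k_i\to\infty$ with $\log q_{k_i}/S_{k_i}\to\tau(\alpha)$. Let $G_\delta$ be the set of $t\in[0,1]$ such that $S_{k_i}^\delta(t)\ge S_{k_i}/2$ for infinitely many $i$.

Suppose that $E\in\Sigma$, that $N(E)\in G_\delta$, and that $\nu([E-r,E+r])=O(r^\gamma)$ for some $0<\gamma\le1$. Proposition 8 and Lemma 9 give, for infinitely many $k=k_i$,
$$c_\delta S_k\le C_\delta k+(2/\gamma)\log q_k+O(1).$$
Since $k\le3\log q_k+1$, we conclude that
$$\gamma\le C_\delta'\,\tau(\alpha).\tag{13}$$

**The upper bound on $\gamma(\alpha)$.** Take $E=\min\Sigma$. Then $N(E)=0$, which lies in $G_{1/4}$. So (13) gives $\gamma(\alpha)\le C\tau(\alpha)$.

**Theorem B(2).** Let $0<\delta<\frac14$. We have $\int_0^1(S_k-S_k^\delta(t))\,dt=2\delta S_k$. By Markov's inequality, each set $\{S_k^\delta\ge S_k/2\}$ has Lebesgue measure at least $1-4\delta$. Hence so does $G_\delta$.

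Since $N$ is continuous, it pushes $\nu$ forward to Lebesgue measure on $[0,1]$. So for $\nu$-almost every $E$ there is $\delta>0$ with $N(E)\in G_\delta$. If $\tau(\alpha)=0$, then (13) excludes every $\gamma>0$ at such an $E$. That is,
$$\liminf_{r\to0}\frac{\log\nu([E-r,E+r])}{\log r}=0\qquad\text{for $\nu$-almost every }E .$$
The set of points with this property has Hausdorff dimension zero [Fa, Proposition 2.3]. This completes the proof of Theorem B. ∎
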